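# Minimax testing and estimation for arbitrary quadratic functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** A signal $f$ is observed through a linear operator $A$ in Gaussian noise, and $Q$ is a quadratic functional. We determine the minimax radius for testing $Q[f]=0$ and the minimax risk for estimating $Q[f]$, with no assumption on $A$ or $Q$. The functional may be indefinite, and no basis needs to diagonalize the functional, the operator and the smoothness class together. For every ellipsoid, and at every noise level, both quantities equal the value of an explicit convex program up to absolute constants, and quadratic statistics attain them. For other symmetric convex classes, the only loss is the square of the type 2 constant. This is a quadratic counterpart of Donoho's theorem on linear functionals. For ellipsoids we also obtain the exact one-sided separation constant whenever two-point lower bounds are negligible. Testing is shown to be as hard as estimating $Q$ when $Q$ is indefinite, and as hard as estimating $\sqrt Q$ when $Q$ is nonnegative. For bounded classes, the rates carry over to random design regression and to the density model.

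## 1. Introduction

### 1.1. Problem statement

Let $\mathbb X$ be a real vector space, $\mathbb H$ a separable Hilbert space and $A:\mathbb X\to\mathbb H$ a known linear map. We observe

$$Y=Af+\varepsilon\xi, \tag{1}$$

where $\xi$ is standard Gaussian white noise on $\mathbb H$ and $\varepsilon>0$ is known. This covers linear inverse problems and Gaussian regression with any fixed design.

A *class* is the unit ball $\Sigma$ of a seminorm $\|\cdot\|_\Sigma$ defined on a subspace of $\mathbb X$. It is an *ellipsoid* if $\|\cdot\|_\Sigma^2$ is a quadratic form. Its *type 2 constant* is the least $T\ge1$ such that

$$\mathbf E\Big\|\sum_j g_jf_j\Big\|_\Sigma^2\le T^2\sum_j\|f_j\|_\Sigma^2$$

for all finite families $(f_j)$, where the $g_j$ are independent $\mathcal N(0,1)$ variables. Ellipsoids have $T=1$. Sobolev and Besov balls with integrability indices in $[2,\infty)$ have $T<\infty$. An intersection of $k$ ellipsoids has $T\le C\sqrt{\log(1+k)}$.

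Given a quadratic form $Q$ on $\mathbb X$ and two classes, we test

$$\mathcal F_0=\{f\in\Sigma_0:Q[f]=0\}\quad\text{against}\quad \mathcal F_1(\rho)=\{f\in\Sigma_1:|Q[f]|\ge\rho^2\}. \tag{2}$$

The main case is $\Sigma_0=\Sigma_1=\Sigma$. Distinct classes are needed for adaptation, and $T$ then denotes the larger of their constants.

Comminges and Dalalyan (2013) studied (2) in regression when $Q$ is diagonal in the axes of an ellipsoid. They asked what happens for nondiagonal $Q$, whether their rates can be attained adaptively, and whether testing a nonnegative $Q$ has the same rate as estimating $\sqrt Q$. We address all three questions through one general theorem.

### 1.2. Background on minimax optimality

The cumulative error of a test $\phi$ is $\sup_{\mathcal F_0}\mathbf P_f(\phi=1)+\sup_{\mathcal F_1}\mathbf P_f(\phi=0)$. Its infimum over all tests is denoted by $\gamma_\varepsilon(\mathcal F_0,\mathcal F_1)$. The separation radius is

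$$r_\gamma=\inf\{\rho>0:\gamma_\varepsilon(\mathcal F_0,\mathcal F_1(\rho))\le\gamma\}.$$

For estimation we use

$$\mathcal R(Q)^2=\inf_{\widehat Q}\sup_{f\in\Sigma}\mathbf E_f(\widehat Q-Q[f])^2,\qquad e_\gamma=\inf\Big\{t:\ \exists\,\widehat Q,\ \sup_{f\in\Sigma}\mathbf P_f(|\widehat Q-Q[f]|>t)\le\gamma\Big\},$$

and define $\mathcal R(\sqrt Q)$ in the same way.

For a *linear* functional on a convex class, these estimation problems have a general solution (Donoho, 1994). The risk is governed by a modulus of continuity over pairs of signals, and affine estimators are nearly minimax. For quadratic functionals, pairs of signals do not give the right order even when $Q[f]=\int f^2$.

### 1.3. Overview of the main contributions

We show that a modulus of continuity does solve the quadratic problem once signals are replaced by covariances $V$, and these are compared through

$$d_\varepsilon(V_0,V_1)=\big\|(\varepsilon^2I+AV_0A^*)^{1/2}-(\varepsilon^2I+AV_1A^*)^{1/2}\big\|_2. \tag{3}$$

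Here $\|\cdot\|_2$ is the Hilbert–Schmidt norm. The results are as follows.

1. For two hypotheses, each given by a class and a quadratic constraint, the distance (3) bounds the minimax error from above and from below (Theorems 1 and 2).
2. The quantities $r_\gamma^2$, $e_\gamma$ and $\mathcal R(Q)$ equal moduli of continuity for (3), within a factor $CT^2$ with $C$ absolute. Quadratic procedures attain them (Theorems 3 and 5).
3. On an ellipsoid, a single condition gives the exact constant for one-sided alternatives, whatever the signature of $Q$ (Theorem 4).
4. Testing has the rate of estimating $Q$ in the indefinite case, and of estimating $\sqrt Q$ in the nonnegative case (Corollary 1 and Theorem 6). The latter statement is false for general convex classes (Proposition 4).
5. A modulus between two classes determines the radii attainable adaptively over $N$ classes, within a factor of order $\log N$ in the squared radius. For testing equality of norms in the irregular regime, adaptation to smoothness is impossible (Corollary 2).
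6. The same moduli give the rates in random design regression and in the density model, for bounded classes (Theorem 7).

### 1.4. Relation to previous work

The study of quadratic functionals goes back to Ibragimov, Nemirovskii and Khas'minskii (1986), Bickel and Ritov (1988), Donoho and Nussbaum (1990) and J. Fan (1991). For detection, see Ermakov (1990), Baraud (2002), Ingster and Suslina (2003) and Ingster, Sapatinas and Suslina (2012). Matching bounds beyond the parametric rate are known in diagonal settings and for particular functionals, such as the bilinear ones of Robins et al. (2009). Cai and Low (2005) showed that quadratic estimators can be suboptimal on $\ell_p$ bodies with $p<2$, so some geometric condition on the class is necessary.

The closest general work is that of Juditsky and Nemirovski (2016, 2020). They construct quadratic tests and estimators for arbitrary $A$ and $Q$ by lifting $f$ to $f\otimes f$ and optimizing an exponential moment bound. Our upper bounds use their device. For quadratic forms, their 2020 paper assesses optimality by comparison with numerically computed lower bounds. To our knowledge, no general matching lower bound was available, and Theorem 2 supplies one.

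For estimating the signal itself, matching linear estimators with least favorable priors is classical (Pinsker, 1980; Donoho, Liu and MacGibbon, 1990; Juditsky and Nemirovski, 2018). Neykov (2025) uses type 2 constants for that problem.

Gaussian priors do not suffice here. They are not supported on the quadric $\{Q=0\}$, and $Q$ may fluctuate under them by much more than the separation. We split each covariance at the noise level, replace its large part by a single vector, and project the remaining Gaussian onto the quadric. The rank reduction in the second step is in the tradition of Dines (1941) and Barvinok (1995). Moduli between two classes were used for linear functionals by Cai and Low (2004).

### 1.5. Organization

Section 2 treats testing, and Section 3 treats estimation and adaptation. Section 4 covers regression and densities. Examples are given in Section 5 and open points in Section 6. All proofs are in the appendices.

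## 2. Minimax testing for general quadratic functionals

### 2.1. Additional notation

The letters $c,C$ denote positive absolute constants, and $g$ denotes a standard Gaussian vector. For operators, $\langle\cdot,\cdot\rangle$ is the trace pairing and $\|\cdot\|_{\rm op}$ is the operator norm.

A *covariance* is a tensor $V=\sum_{j=1}^m v_j\otimes v_j$ with $v_j\in\mathbb X$. We write $V=RR^*$, where $R:\mathbb R^m\to\mathbb X$ has columns $v_j$, and set

$$Q[V]=\mathbf E\,Q[Rg],\qquad S_V=AVA^*=(AR)(AR)^*.$$

We write $V\preceq V'$ if $V'-V$ is a covariance. Let $\mathcal V(\Sigma)$ be the set of covariances dominated by a convex combination of tensors $f\otimes f$ with $f\in\Sigma$. This set is convex. For an ellipsoid it is $\{V:\sum_j\|v_j\|_\Sigma^2\le1\}$. Conditional Jensen's inequality gives, for $RR^*\in\mathcal V(\Sigma)$,

$$\mathbf E\|Rg\|_\Sigma^2\le T^2,\qquad \|Ry\|_\Sigma\le T|y|. \tag{4}$$

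The function $d_\varepsilon^2$ is jointly convex, because $(P_0,P_1)\mapsto{\rm Tr}(P_0^{1/2}P_1^{1/2})$ is jointly concave on positive matrices (Lieb, 1973).

### 2.2. Quadratic tests and their error rate

Let $H$ be a self-adjoint Hilbert–Schmidt operator with eigenvalues $\lambda_j$, and let $Y_j$ be the coordinates of $Y$ in its eigenbasis. Put

$$U_H=\sum_j\lambda_j(\varepsilon^{-2}Y_j^2-1).$$

A *quadratic test* has the form $\mathbf 1\{U_H>t\}$. A *quadratic estimator* is an affine function of some $U_H$.

Take quadratic forms $Q_0,Q_1$ and intervals $I_0,I_1$, possibly reduced to points. For $r\ge1$ define

$$\mathcal G_i(r)=\{f\in r\Sigma_i:Q_i[f]\in I_i\},$$

$$\Delta=\varepsilon^{-1}\inf\{d_\varepsilon(V_0,V_1):V_i\in\mathcal V(\Sigma_i),\ Q_i[V_i]\in I_i\}.$$

**Theorem 1.** *If $\mathcal G_0(1)$ and $\mathcal G_1(1)$ are nonempty, some quadratic test between them has cumulative error at most $2e^{-\Delta^2/48}$.*

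### 2.3. Lower bound

The next proposition turns any pair of covariances into priors that satisfy the quadratic constraints exactly.

**Proposition 1.** *Let $V_i\in\mathcal V(\Sigma_i)$ and $d_\varepsilon(V_0,V_1)\le u\varepsilon$, with $u>0$. There are Gaussian elements $h_i=\mu_i+R_ig$, with covariances $W_i\in\mathcal V(\Sigma_i)$, and elements $f_i=f_i(g)$ such that:*

* *(i) $Q_i[f_i]=Q_i[V_i]$ and $f_i\in20T\Sigma_i$ almost surely;*
* *(ii) $\mathbf E\|A(f_i-h_i)\|^2\le325\varepsilon^2$, and $(\mathbf E\|A(f_i-h_i)\|^k)^{1/k}\le C\varepsilon\sqrt k$ for $k\ge1$;*
* *(iii) $\|A(\mu_1-\mu_0)\|^2\le48u^2\varepsilon^2$, $\ \|S_{W_1}-S_{W_0}\|_2\le2u\varepsilon^2$ and $S_{W_i}\preceq\varepsilon^2I$.*

It gives a converse to Theorem 1 that is valid for all tests.

**Theorem 2.** *For $a\in(0,1]$, the minimax error $\gamma=\gamma_{\varepsilon/a}(\mathcal G_0(20T),\mathcal G_1(20T))$ satisfies*

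$$\gamma(2-\gamma)\ge\exp\{-650\,a^2(1+\Delta^2)\}.$$

### 2.4. Minimax rate of separation

Define

$$\omega(u)=\sup\big\{|Q[V_1]|:\ V_i\in\mathcal V(\Sigma_i),\ Q[V_0]=0,\ d_\varepsilon(V_0,V_1)\le u\varepsilon\big\}.$$

For each sign of $Q[V_1]$, this maximizes a linear function over a convex set.

**Theorem 3.** *For all $A,Q,\Sigma_0,\Sigma_1$, all $\varepsilon>0$ and all $\gamma\in(0,1/4]$,*

$$cT^{-2}\,\omega\big(\sqrt{\log(1/\gamma)}\big)\le r_\gamma^2\le100\,\omega\big(\sqrt{\log(1/\gamma)}\big).$$

*The upper bound is achieved by the maximum of two quadratic tests.*

*Remark 1.* If $S_{V_i}=v_iI_m$, then $d_\varepsilon=\sqrt m\,|\sqrt{\varepsilon^2+v_1}-\sqrt{\varepsilon^2+v_0}|$. For $v_i\ll\varepsilon^2$, this is the scale of a chi-square test. For $v_i\gg\varepsilon^2$, it is the difference between the signal norms. The single expression (3) thus contains both sides of the usual elbow.

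### 2.5. Exact separation constant

Let $\Sigma_0=\Sigma_1=\Sigma$, and let $r_\gamma^+$ be the separation radius for the one-sided alternative $\{f\in\Sigma:Q[f]\ge\rho^2\}$. It equals $r_\gamma$ when $Q\ge0$. Set

$$w_\varepsilon(z)=\sup\{Q[V_1]:\ V_i\in\mathcal V(\Sigma),\ Q[V_0]=0,\ \|S_{V_1}-S_{V_0}\|_2\le z\varepsilon^2\},$$

$$\ell_\varepsilon=\sup\{|Q[f_1]|:\ f_i\in\Sigma,\ Q[f_0]=0,\ \|A(f_1-f_0)\|\le\varepsilon\}.$$

The quantity $\ell_\varepsilon$ is the separation given by two-point arguments. Write $z_\alpha$ for the $\alpha$-quantile of $\mathcal N(0,1)$ and $\Phi$ for its distribution function.

**Theorem 4.** *Fix $A$, an ellipsoid $\Sigma$, and a quadratic form $Q$ that is bounded on $\Sigma$ and takes a positive value there. If $\ell_\varepsilon=o(w_\varepsilon(1))$ as $\varepsilon\to0$, then for every $\gamma\in(0,1)$,*

$$(r_\gamma^+)^2\sim w_\varepsilon\big(2\sqrt2\,z_{1-\gamma/2}\big),$$

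*and quadratic tests attain this constant.*

## 3. Estimation and adaptation

### 3.1. Estimation of the functional

In this subsection and the next, $\Sigma_0=\Sigma_1=\Sigma$. Let

$$\Omega(u)=\sup\{Q[V_1]-Q[V_0]:\ V_i\in\mathcal V(\Sigma),\ d_\varepsilon(V_0,V_1)\le u\varepsilon\}.$$

**Theorem 5.** *For all $A,Q,\Sigma,\varepsilon$ and all $\gamma\in(0,1/4]$, with $u=\sqrt{\log(1/\gamma)}$,*

$$cT^{-2}\Omega(1)\le\mathcal R(Q)\le4\,\Omega(1),\qquad cT^{-2}\Omega(u)\le e_\gamma\le100\,\Omega(u).$$

*Quadratic estimators achieve both upper bounds. Within a factor $CT^2$, the risk $\mathcal R(Q)$ also equals*

$$\inf_H\Big\{\sup_{f\in\Sigma}\big|Q[f]-\langle HAf,Af\rangle\big|+\varepsilon\sup_{f\in\Sigma}\|HAf\|+\varepsilon^2\|H\|_2\Big\}. \tag{5}$$

**Corollary 1.** *If both $m_\pm=\sup_\Sigma(\pm Q)$ lie in $(0,\infty)$, then*

$$\frac{\min(m_+,m_-)}{2T^2\max(m_+,m_-)}\,\Omega(u)\le\omega(u)\le\Omega(u).$$

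*Hence, if $T<\infty$, then $r_\gamma^2\asymp\mathcal R(Q)$ as $\varepsilon\to0$ for every fixed bounded indefinite functional.*

### 3.2. Estimation of its square root

Put $\omega^0(\Sigma)=\sup\{|Q[V]|:V\in\mathcal V(\Sigma),\ \|S_V\|_2\le\varepsilon^2\}$.

**Theorem 6.** *If $Q\ge0$, then both $r_{1/4}^2$ and $\mathcal R(\sqrt Q)^2$ lie between $cT^{-2}\omega^0(\Sigma)$ and $C\omega^0(\Sigma)$.*

This extends to all nonnegative functionals the coincidence of rates known for the $L_2$ norm (Lepski, Nemirovski and Spokoiny, 1999).

### 3.3. Adaptive tests

An adaptive test must control its type I error on the largest class under consideration. Let $\Sigma_1,\dots,\Sigma_N\subset\Sigma_0$ be classes with type 2 constants at most $T$. Let $\omega_j$ be the modulus $\omega$ for the pair $(\Sigma_0,\Sigma_j)$.

**Corollary 2.** *Consider testing $\mathcal F_0$ against $\bigcup_j\{f\in\Sigma_j:|Q[f]|\ge\rho_j^2\}$ with cumulative error at most $\gamma\le1/4$.*

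* *(a) It suffices that $\rho_j^2>100\,\omega_j(\sqrt{\log(N/\gamma)})$ for all $j$. It is necessary that $\rho_j^2\ge cT^{-2}\omega_j(\sqrt{\log(1/\gamma)})$ for all $j$. These two values of $\omega_j$ differ by a factor at most $1+\log N$.*
* *(b) If $Q$ takes both values $\pm m$ on $\Sigma_j$, then $\omega_j(1)\ge\frac12\min\{m,\omega^0(\Sigma_0)\}$.*

By (b), for an indefinite functional the roughest class limits the rate, however smooth the alternative is.

## 4. Regression with random design and the density model

Let $\nu$ be a known probability measure. Assume that $A$ maps linearly into measurable functions, and that $\sup_t|Af(t)|\le B$ on the classes involved. We take $\mathbb H=L_2(\nu)$ and consider $n\ge2$ independent observations from one of three models.

* **[M1]** $x_j=Af(t_j)+\xi_j$, with $t_j\sim\nu$ and independent $\mathcal N(0,1)$ noise. The classes are ellipsoids.
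* **[M2]** The same regression, with arbitrary classes and an unknown noise law satisfying $\mathbf E[\xi_j|t_j]=0$ and $\mathbf E[\xi_j^2|t_j]\le1$. Risks include a supremum over this law.
* **[M3]** $t_j$ has density $1+Af$ with respect to $\nu$. Here $B\le1$, and $\mathbb H$ is the subspace of centered functions.

**Theorem 7.** *Compute the moduli with $\varepsilon=n^{-1/2}$, and let $\gamma\le1/4$. In each of [M1]–[M3],*

$$r_\gamma^2\asymp\omega(1),\qquad\mathcal R(Q)\asymp\Omega(1),\qquad\text{and, if }Q\ge0,\quad\mathcal R(\sqrt Q)^2\asymp\omega^0(\Sigma).$$

*The constants depend only on $T$, $B$ and $\gamma$. Procedures based on U-statistics of order two achieve these rates.*

## 5. Examples

All examples are in model (1).

### 5.1. A nondiagonal functional

Let $A$ be the identity on $L_2([0,1]^2)$, and let $\theta_{kl}$, $k,l\ge1$, be the coefficients of $f$ in a tensor product basis $\varphi_k(s)\varphi_l(t)$. For $0<\sigma_1<\sigma_2$, take

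$$\Sigma=\Big\{\sum_{k,l}(k^{2\sigma_1}+l^{2\sigma_2})\theta_{kl}^2\le1\Big\},\qquad Q[f]=\iint f(s,t)f(t,s)\,ds\,dt.$$

**Proposition 2.** *For fixed $\gamma\le1/4$, as $\varepsilon\to0$,*

$$r_\gamma^2\asymp\mathcal R(Q)\asymp\varepsilon+\big(\varepsilon^2\sqrt{\log(1/\varepsilon)}\big)^{2\sigma_2/(2\sigma_2+1)}.$$

The rate depends only on the larger smoothness index. For $\int f^2$ it depends on the harmonic mean of the two.

### 5.2. Testing equality of norms

Let $A$ be the identity on pairs of signals with coefficients $(\theta_{1l},\theta_{2l})$, $l\in\mathbb Z^d\setminus\{0\}$. Put $c_l=\sum_j|2\pi l_j|^{2\sigma_j}$ and $q_l=\prod_j|2\pi l_j|^{2\alpha_j}$, and take

$$\Sigma=\Big\{\sum_l c_l(\theta_{1l}^2+\theta_{2l}^2)\le1\Big\},\qquad Q=\sum_lq_l(\theta_{2l}^2-\theta_{1l}^2).$$

Let $\bar\sigma$ be the harmonic mean of the $\sigma_j$, and assume $\beta=\sum_j\alpha_j/\sigma_j<1$. Comminges and Dalalyan (2013) evaluate the extremal problem

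$$w^+(z)=\sup\{\langle q,v\rangle:\ v\ge0,\ \langle c,v\rangle\le1,\ \|v\|_2\le z\varepsilon^2\},$$

whose value is of order $\varepsilon^{\kappa}$ with $\kappa=8\bar\sigma(1-\beta)/(4\bar\sigma+d)$. For equality of norms they obtain the rate but no constant.

**Proposition 3.** *In the irregular regime $\kappa<1$, we have $(r_\gamma^+)^2\sim2w^+(2z_{1-\gamma/2})$. Moreover, for $\gamma\le1/4$, restricting the alternative in (2) to a smoother Sobolev ellipsoid leaves $r_\gamma^2$ of order $\varepsilon^\kappa$.*

### 5.3. Convexity alone is not enough

**Proposition 4.** *There is a sequence of problems, with $\Sigma$ an $\ell_1$ ball and $Q$ positive definite, in which $r_{1/4}\to0$ while $\liminf\mathcal R(\sqrt Q)\ge1/2$.*

## 6. Conclusion and outlook

On classes of type 2, finding the minimax rate for a quadratic functional reduces to a convex program, as it does for a linear functional. The numerical constants have not been optimized.

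Three points remain open. Theorem 4 gives no constant when two-point bounds contribute to the rate. Corollary 2 leaves a logarithmic gap in the number of classes. Theorem 7 requires bounded classes and gives rates only, so it does not contain the exact constants that Comminges and Dalalyan obtain in regression for diagonal nonnegative functionals.

## Appendix A. Proofs of the results of Section 2

We abbreviate $S_i=S_{V_i}$. Any computation with one pair $(V_0,V_1)$ takes place in the finite-dimensional space $\mathbb K$ spanned by the ranges of $S_0$ and $S_1$.

For symmetric matrices $M,M'$ with eigenpairs $(\lambda_j,e_j)$ and $(\lambda'_k,e'_k)$,

$$\|\varphi(M)-\varphi(M')\|_2^2=\sum_{j,k}\big(\varphi(\lambda_j)-\varphi(\lambda_k')\big)^2\langle e_j,e_k'\rangle^2. \tag{6}$$

A scalar Lipschitz bound for $\varphi$ therefore holds also in Hilbert–Schmidt norm. For $s\in(0,1]$ this gives

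$$d_\varepsilon(V_0,V_1)\le\frac{\|S_1-S_0\|_2}{2\varepsilon},\qquad d_\varepsilon(sV_0,sV_1)\le\sqrt s\,d_\varepsilon(V_0,V_1),\qquad d_{s\varepsilon}\le\frac{d_\varepsilon}s. \tag{7}$$

The functions used are $\sqrt{\varepsilon^2+x}$ on $[0,\infty)$, then $\sqrt{\varepsilon^2+s(x^2-\varepsilon^2)}$ and $\sqrt{x^2-\varepsilon^2+s^2\varepsilon^2}$ on $[\varepsilon,\infty)$. Scaling the covariances now gives, for $\lambda\ge1$,

$$\omega(\lambda u)\le\lambda^2\omega(u),\qquad\Omega(\lambda u)\le\lambda^2\Omega(u),\qquad w_\varepsilon(\lambda z)\le\lambda w_\varepsilon(z). \tag{8}$$

### A.1. Proof of Theorem 1

Replacing $A$ by $A/\varepsilon$, we assume $\varepsilon=1$.

**Lemma 1.** *Let $d=d_1(V_0,V_1)$. There is a self-adjoint $G$ of finite rank with*

$$\|G\|_{\rm op}\le1,\qquad\langle G,S_1-S_0\rangle=d^2,\qquad\langle G^2,2I+S_0+S_1\rangle\le\tfrac32d^2.$$

*Proof.* On $\mathbb K$, put $X_i=(I+S_i)^{1/2}$, $Z=X_0+X_1$ and $E=X_1-X_0$. Then

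$$S_1-S_0=\tfrac12(ZE+EZ),\qquad 2I+S_0+S_1=\tfrac12(Z^2+E^2).$$

The matrix $G=2\int_0^\infty e^{-sZ}Ee^{-sZ}ds$ solves $GZ+ZG=2E$, which gives the equality. Since $-Z\preceq E\preceq Z$, we have $\|G\|_{\rm op}\le1$, and so $\|GE\|_2\le d$. Finally,

$$4d^2=2\|GZ\|_2^2+2\,{\rm Tr}(GZGZ)\ge2\|GZ\|_2^2.$$

The last claim follows by adding the bounds on $\|GZ\|_2^2$ and $\|GE\|_2^2$. ∎

**Lemma 2.** *Let $\mathcal P$ be a convex set and $\mathcal H$ a closed convex subset of a Hilbert space. Let $F(H;P)$ be affine in $P$, and concave and continuous in $H$ with bounded superlevel sets in $\mathcal H$. If each $P\in\mathcal P$ admits an $H\in\mathcal H$ with $F(H;P)\ge t$, then a single $H$ works for all $P$.*

*Proof.* The sets $\{H:F(H;P)\ge t\}$ are weakly compact. For finitely many $P_j$, the minimax theorem (K. Fan, 1953), applied on the simplex of their weights, gives $\sup_H\min_jF(H;P_j)\ge t$. The supremum is attained by weak compactness. These sets therefore have the finite intersection property. ∎

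The mean and variance of $U_H$ are

$$m_H(f)=\langle HAf,Af\rangle,\qquad v_H(f)=4\|HAf\|^2+2\|H\|_2^2.$$

For $y\sim\mathcal N(x,1)$ and $|\lambda|\le1/4$,

$$\log\mathbf Ee^{\lambda(y^2-1)}=\frac{\lambda x^2}{1-2\lambda}-\frac12\log(1-2\lambda)-\lambda\le\lambda x^2+4\lambda^2x^2+2\lambda^2.$$

Consequently

$$\log\mathbf E_fe^{\pm(U_H-m_H(f))}\le v_H(f)\qquad\text{if }\|H\|_{\rm op}\le1/4. \tag{9}$$

Define $\Psi(H;V_0,V_1)=\langle H,S_1-S_0\rangle-4\langle H^2,I+S_0+S_1\rangle$. By Lemma 1,

$$\Psi(G/12;V_0,V_1)\ge d_1(V_0,V_1)^2/24. \tag{10}$$

Lemma 2 gives one $H$ with $\|H\|_{\rm op}\le1/4$ and $\Psi\ge\Delta^2/24$ for all pairs in the definition of $\Delta$. For $V_i=f_i\otimes f_i$, the value of $\Psi$ is $(m_H-v_H)(f_1)-(m_H+v_H)(f_0)$. Thus there is a $t$ such that

$$m_H+v_H\le t-\Delta^2/48\ \text{ on }\mathcal G_0(1),\qquad m_H-v_H\ge t+\Delta^2/48\ \text{ on }\mathcal G_1(1). \tag{11}$$

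By (9) and Markov's inequality, each error of $\mathbf 1\{U_H>t\}$ is at most $e^{-\Delta^2/48}$. ∎

### A.2. Proof of Proposition 1

**Lemma 3 (splitting).** *For every $\eta>0$, one can write $V_i=L_iL_i^*+W_i$, with linear maps $L_i:\mathbb K\to\mathbb X$ and covariances $W_i$, so that $S_{W_i}=\eta^2S_i(\eta^2I+S_i)^{-1}$ and*

$$\|A(L_1-L_0)\|_2\le2d_\eta(V_0,V_1),\qquad\|S_{W_1}-S_{W_0}\|_2\le\min\{2\eta\,d_\eta(V_0,V_1),\ \|S_1-S_0\|_2\}.$$

*Proof.* Write $V_i=F_iF_i^*$ and $X_i=(\eta^2I+S_i)^{1/2}$. The map $P_i=(AF_i)^*X_i^{-1}$ is a contraction. Set $L_i=F_iP_i$ and $W_i=F_i(I-P_iP_i^*)F_i^*$. Then

$$AL_i=X_i-\eta^2X_i^{-1},\qquad S_{W_i}=\eta^2I-\eta^4X_i^{-2}.$$

On $[\eta,\infty)$, these two functions of $X_i$ have Lipschitz constants $2$ and $2\eta$. The second is also a 1-Lipschitz function of $S_i$. Apply (6). ∎

**Lemma 4 (rank reduction).** *Let $q_0,q_1$ be quadratic forms and $N$ a seminorm on $\mathbb R^k$. There is a $y$ with $q_i(y)=\mathbf Eq_i(g)$ for $i=0,1$, and $N(y)^2\le4\,\mathbf EN(g)^2$.*

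*Proof.* We first merge two vectors $x,x'$ into one. Let $B_i$ be the $2\times2$ matrix of $(a,b)\mapsto q_i(ax+bx')$. Symmetric $2\times2$ matrices form a three-dimensional space, so some $D\ne0$ is orthogonal to both $B_0$ and $B_1$. Choose its sign so that ${\rm Tr}\,D\le0$.

Then $D$ has a negative eigenvalue, and $I+sD$ is positive semidefinite and singular for some $s>0$. Write $I+sD=(a,b)^\top(a,b)$, so that $a^2+b^2\le2$. It follows that

$$q_i(ax+bx')=q_i(x)+q_i(x'),\qquad N(ax+bx')^2\le2N(x)^2+2N(x')^2.$$

The vector $\mathbf E(q_0,q_1,N^2)(g)$ lies in the convex hull of the cone $\{(q_0,q_1,N^2)(x)\}\subset\mathbb R^3$. By Carathéodory's theorem, it is a sum of three elements of this cone. Two merges finish the proof. ∎

**Lemma 5 (projection).** *Let $\mu\in\mathbb X$, $W=RR^*$ and $\mathcal Z=\{y:Q[\mu+Ry]=Q[\mu]+Q[W]\}$. Then $\mathbf E\,{\rm dist}(g,\mathcal Z)^2\le64$.*

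*Proof.* After a rotation, the polynomial $p(y)=Q[\mu+Ry]-Q[\mu]-Q[W]$ equals $\sum_j\{\lambda_j(y_j^2-1)+b_jy_j\}$. We may assume $p\not\equiv0$.

The variance of $p(g)$ is $\sigma^2=\sum_j(2\lambda_j^2+b_j^2)$. Its fourth cumulant is $48\sum_j(\lambda_j^4+\lambda_j^2b_j^2)\le12\sigma^4$. Hence $\mathbf Ep^4\le15\sigma^4$, and Hölder's inequality gives $(\mathbf E|p|)^2\ge\sigma^2/15$. Since $\mathbf Ep_\pm=\mathbf E|p|/2$, the Cauchy–Schwarz inequality gives $\mathbf P(\pm p>0)\ge1/60$.

The function $s={\rm sign}(p)\,{\rm dist}(\cdot,\mathcal Z)$ is 1-Lipschitz, so ${\rm Var}\,s(g)\le1$ by the Gaussian Poincaré inequality. It takes each sign with probability at least $1/60$. Chebyshev's inequality then gives $(\mathbf Es)^2\le60$. ∎

We now prove the proposition. Apply Lemma 3 with $\eta=\varepsilon$. Then apply Lemma 4 with $q_i=Q_i\circ L_i$ and

$$N(y)^2=\frac{\|L_0y\|_{\Sigma_0}^2+\|L_1y\|_{\Sigma_1}^2}{T^2}+\frac{\|A(L_1-L_0)y\|^2}{4u^2\varepsilon^2}.$$

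By (4) and Lemma 3, $\mathbf EN(g)^2\le3$. The vectors $\mu_i=L_iy$ therefore satisfy

$$\|\mu_i\|_{\Sigma_i}\le4T,\qquad Q_i[\mu_i]+Q_i[W_i]=Q_i[V_i],$$

and (iii) holds.

Fix $i$ and write $W_i=R_iR_i^*$. Let $\mathcal Z$ be the set of Lemma 5 for $(Q_i,\mu_i,R_i)$, and let $g'$ be a measurably chosen point of $\mathcal Z$ nearest to $g$. By (4),

$$\big(\mathbf E\|\mu_i+R_ig'\|_{\Sigma_i}^2\big)^{1/2}\le4T+T+8T=13T.$$

Put $\mathcal Z'=\{y\in\mathcal Z:\mu_i+R_iy\in20T\Sigma_i\}$ and $s'={\rm dist}(g,\mathcal Z')$. Markov's inequality gives

$$\mathbf P(s'\le16)\ge1-\tfrac{169}{400}-\tfrac14>\tfrac14.$$

As $s'$ is 1-Lipschitz in $g$, its variance is at most one. Thus $\mathbf Es'\le18$ and $\mathbf Es'^2\le325$. Gaussian concentration gives $(\mathbf Es'^k)^{1/k}\le C\sqrt k$.

Let $g''$ be a point of $\mathcal Z'$ nearest to $g$, and set $f_i=\mu_i+R_ig''$. Then (i) holds by construction, and (ii) follows from $\|AR_i\|_{\rm op}\le\varepsilon$. ∎

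### A.3. Proof of Theorem 2

Take $u>\Delta$, an admissible pair with $d_\varepsilon\le u\varepsilon$, and the priors of Proposition 1. Observing at noise level $\varepsilon/a$ amounts to observing $aAf+\varepsilon\xi$. By sufficiency we work in $\mathbb K$.

Set $b_0=-b_1=A(\mu_1-\mu_0)/2$. Let $D_0$ and $D_1$ be the positive and negative parts of $D=S_{W_1}-S_{W_0}$. Then

$$A\mu_0+b_0=A\mu_1+b_1,\qquad S_{W_0}+D_0=S_{W_1}+D_1. \tag{12}$$

Let $i$ be uniform on $\{0,1\}$ and independent of $g$. Define two laws of $(i,g,Y)$ through the conditional distribution of $Y$:

$$\mathbf P:\ \mathcal N(aAf_i,\ \varepsilon^2I),\qquad\widetilde{\mathbf P}:\ \mathcal N\big(a(Ah_i+b_i),\ \varepsilon^2I+a^2D_i\big).$$

By (12), $Y$ is independent of $i$ under $\widetilde{\mathbf P}$. Since $x-\log(1+x)\le x^2/2$ for $x\ge0$,

$$K:={\rm KL}(\widetilde{\mathbf P}\,\|\,\mathbf P)\le\frac{a^2\,\mathbf E\|A(h_i-f_i)+b_i\|^2}{2\varepsilon^2}+\frac{a^4\|D\|_2^2}{4\varepsilon^4}\le a^2(325+13u^2).$$

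Let $\phi$ have cumulative error $\gamma'\le1$. Then $q=\mathbf P(\phi\ne i)\le\gamma'/2$, whereas $\widetilde{\mathbf P}(\phi\ne i)=1/2$. Data processing gives $-\frac12\log(4q(1-q))\le K$. Therefore

$$\gamma'(2-\gamma')\ge e^{-2K}. \tag{13}$$

Take the infimum over $\phi$ and let $u\downarrow\Delta$. ∎

### A.4. Proof of Theorem 3

Let $u=\sqrt{\log(1/\gamma)}>1$. If $\rho^2>\omega(10u)$, each one-sided problem has $\Delta\ge10u$. Combining the two tests of Theorem 1 gives error at most $4e^{-100u^2/48}\le4\gamma^2\le\gamma$. The upper bound follows from (8).

For the lower bound, take any $V_i\in\mathcal V(\Sigma_i)$ with $d_\varepsilon\le u\varepsilon$, and let $a=1/(100T)$. The priors $af_i$ are supported on

$$\{f\in\Sigma_i:Q[f]=a^2Q[V_i]\}.$$

By (13), any test between these two sets with error $\gamma'\le1$ has

$$\gamma'(2-\gamma')\ge\gamma^{0.13}>4\gamma(1-\gamma),\qquad\text{so that}\quad\gamma'>2\gamma. \tag{14}$$

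Taking pairs with $Q[V_0]=0$ yields $r_\gamma^2\ge a^2\omega(u)$. ∎

### A.5. Proof of Theorem 4

Since $w_\varepsilon(1)$ is bounded, $\ell_\varepsilon\to0$. Write ${\rm tr}_\Sigma(RR^*)=\mathbf E\|Rg\|_\Sigma^2$. The next lemma replaces the large parts of the two covariances by a common vector.

**Lemma 6.** *Fix $\Lambda>0$ and $\delta\in(0,1)$. Let $V_i\in\mathcal V(\Sigma)$ satisfy $Q[V_0]=0\le Q[V_1]$ and $d_\varepsilon(V_0,V_1)\le\Lambda\varepsilon$. Let $W_i$ be given by Lemma 3 with $\eta=\delta\varepsilon$. There are $V_i'=\mu\otimes\mu+R_i'R_i'^*\in\mathcal V(\Sigma)$ such that*

$$Q[V_0']=0,\qquad Q[V_1']\ge(1-o(1))\,Q[V_1]-O(\ell_\varepsilon),$$

$$\|R_i'y\|_\Sigma\le\sqrt\delta\,|y|,\qquad\|AR_i'\|_{\rm op}\le\delta\varepsilon,\qquad\|S_{V_1'}-S_{V_0'}\|_2\le\|S_{W_1}-S_{W_0}\|_2+2\delta^{3/2}\varepsilon^2.$$

*The remainders, as $\varepsilon\to0$, are uniform over the pairs.*

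*Proof.* Write $W_i=R_iR_i^*$ and diagonalize the form $\|R_iy\|_\Sigma^2$. At most $1/\delta$ of its eigenvalues exceed $\delta$. Let $R_i''$ consist of the corresponding columns and $R_i'$ of the others. Then

$$\|AR_i''\|_2^2\le\delta\varepsilon^2,\qquad\|(AR_i'')(AR_i'')^*\|_2\le\delta^{3/2}\varepsilon^2.$$

This gives the last three bounds of the lemma, whatever $\mu$ is.

Pad the $R_i''$ with zero columns to a common size. Put $\widetilde L_i=[L_i,R_i'']$ and $M_i=\widetilde L_i\widetilde L_i^*$, so that $V_i=M_i+R_i'R_i'^*$. By Lemma 3 and (7), $\|A(\widetilde L_1-\widetilde L_0)\|_2=O(\varepsilon)$.

The two maps $F_i=[\widetilde L_i,R_0']$ satisfy $\mathbf E\|F_ig\|_\Sigma^2\le2$ and

$$\mathbf EQ[F_0g]=0,\qquad\mathbf EQ[F_1g]=Q[M_1]-Q[M_0].$$

Apply Lemma 4 to $Q\circ F_i$, with $N(y)^2=\sum_i\|F_iy\|_\Sigma^2+\varepsilon^{-2}\|A(F_1-F_0)y\|^2$. After division by a constant, the resulting vectors $F_iy$ are admissible in the definition of $\ell_\varepsilon$. Thus

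$$Q[M_1]-Q[M_0]=O(\ell_\varepsilon).$$

We now choose $\mu$ with

$$Q[\mu]=Q[M_0],\qquad\|\mu\|_\Sigma^2\le\min_i{\rm tr}_\Sigma M_i+o(1).$$

If $Q[M_0]=0$, take $\mu=0$. If $Q[M_0]>0$, then $m_+=\sup_\Sigma Q$ is a fixed positive number, and ${\rm tr}_\Sigma M_i\ge Q[M_i]/m_+=Q[M_0]/m_++o(1)$. A multiple of a near maximizer of $Q$ on $\Sigma$ then works. If $Q[M_0]<0$, apply the same argument to $-Q$.

The covariances $\mu\otimes\mu+R_i'R_i'^*$ have ${\rm tr}_\Sigma\le1+o(1)$, and $Q$ takes the values $0$ and $Q[V_1]+O(\ell_\varepsilon)$ on them. Multiplying both by $1-o(1)$ finishes the proof. ∎

Put $z^*=2\sqrt2\,z_{1-\gamma/2}$.

*Lower bound.* Fix $0<z<z^*$ and take a pair that nearly attains $w_\varepsilon(z)$. By (7), Lemma 6 applies. It gives

$$Q[V_1']\ge(1-o(1))\,w_\varepsilon(z),\qquad\|S_{V_1'}-S_{V_0'}\|_2\le(z+2\delta^{3/2})\varepsilon^2.$$

Let $h_i=\mu+R_i'g$ and $f_i=\mu+R_i'g'$, where $g'$ is the projection of $g$ onto the set of Lemma 5. Then $Q[f_i]=Q[V_i']$ and $\mathbf E\|A(f_i-h_i)\|\le8\delta\varepsilon$.

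The variable $\|h_i\|_\Sigma$ has mean at most $1$ and variance at most $\delta$. Hence $\mathbf E(\|f_i\|_\Sigma-1)_+^2\le81\delta$. With $a=(1+\delta^{1/4})^{-1}$, we get $\mathbf P(af_i\notin\Sigma)\le81\sqrt\delta$.

The law of $Y$ under the prior $af_i$ is within $8\delta$, in total variation, of its law under $ah_i$. An affine map sends these two Gaussian laws to $\mathcal N(0,I)$ and $\mathcal N(0,I+E)$, where $\|E\|_2\le z+2\delta^{3/2}$ and $\|E\|_{\rm op}\le\delta^2$.

By Lyapunov's theorem, as $\delta\to0$ their log-likelihood ratio is asymptotically $\mathcal N(\mp s^2/2,s^2)$ under the two laws, with $s^2=\|E\|_2^2/2$. This holds uniformly over such $E$. Their minimal cumulative error is therefore at least $2\Phi(-z/(2\sqrt2))-o_\delta(1)$.

Since $z<z^*$, the minimax error exceeds $\gamma$ when $\delta$ is small. Thus $(r_\gamma^+)^2\ge a^2(1-o(1))w_\varepsilon(z)$. Let $\delta\to0$ and $z\uparrow z^*$, using (8).

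*Upper bound.* Fix $z>z^*$, $\tau>0$ and a large $k$. Normalize $\varepsilon=1$ by rescaling $A$. We claim that the following holds once the original $\varepsilon$ is small. Every pair in $\mathcal V(\Sigma)$ with $Q[V_0]=0$ and $Q[V_1]\ge(1+\tau)w_\varepsilon(z)$ admits an $H$ such that

$$\|H\|_2\le1,\qquad\|H\|_{\rm op}\le1/k,\qquad\langle H,S_1-S_0\rangle-k\langle H^2,S_0+S_1\rangle\ge z-1/k. \tag{15}$$

Suppose first that $d=d_1(V_0,V_1)>\Lambda$. By Lemma 1, $H=2zG/d^2$ satisfies (15) when $\Lambda=\Lambda(k,z)$ is large.

Suppose now that $d\le\Lambda$, and apply Lemma 6 with a small $\delta$. Set $E=S_{W_1}-S_{W_0}$ and $e=\|E\|_2$. For small $\varepsilon$ we have $Q[V_1']>w_\varepsilon(z)$, so the definition of $w_\varepsilon$ forces $e>z-2\delta^{3/2}$.

Put $X_i=(\delta^2I+S_i)^{1/2}$ and $P_i=\delta^2X_i^{-2}$. The $P_i$ are contractions, and the resolvent identity gives

$$E=P_1(S_1-S_0)P_0=P_0(S_1-S_0)P_1.$$

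Take $H=(P_0EP_1+P_1EP_0)/(2e)$. As $\|E\|_{\rm op}\le\delta^2$,

$$\|H\|_2\le1,\qquad\|H\|_{\rm op}\le\delta^2/e,\qquad\langle H,S_1-S_0\rangle=e.$$

Moreover $\|X_jP_j\|_{\rm op}\le\delta$, and $\|X_1-X_0\|_2\le\Lambda/\delta$ by (7). So $\|X_iP_jE\|_2\le\delta(e+\Lambda)$ for all $i,j$, and

$$\langle H^2,S_i\rangle\le\|X_iH\|_2^2\le\delta^2(1+\Lambda/e)^2.$$

A small enough $\delta=\delta(k,z)$ gives (15).

By Lemma 2, one $H$ satisfies (15) for all these pairs. With $s=(z-1/k)/2$, there is thus a threshold $t$ such that $m_H+k\|HAf\|^2\le t-s$ under the null and $m_H-k\|HAf\|^2\ge t+s$ under the alternative.

Write

$$U_H=m_H(f)+2\|HAf\|\zeta+\Xi,\qquad\zeta\sim\mathcal N(0,1),\quad\Xi=\sum_j\lambda_j(\xi_j^2-1).$$

Since $2\|HAf\|\,|\zeta|\le k\|HAf\|^2+\zeta^2/k$, the two errors are at most $\mathbf P(\pm\Xi+\zeta^2/k\ge s)$. We have ${\rm Var}\,\Xi\le2$ and $\max_j|\lambda_j|\le1/k$. By Lyapunov's theorem, each error is at most $\Phi(-z/(2\sqrt2))+o_k(1)$, which is below $\gamma/2$ for large $k$.

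Hence $(r_\gamma^+)^2\le(1+\tau)w_\varepsilon(z)$ for small $\varepsilon$. Let $\tau\to0$ and $z\downarrow z^*$, using (8). ∎

## Appendix B. Proofs of the results of Section 3

We normalize $\varepsilon=1$.

### B.1. Proof of Theorem 5

By (14), no estimator has error below $a^2(Q[V_1]-Q[V_0])/2$ with probability $1-\gamma$ uniformly on $\Sigma$. Thus $e_\gamma\ge a^2\Omega(u)/2$. Markov's inequality gives $\mathcal R(Q)\ge e_{1/4}/2$. This proves both lower bounds.

For the upper bounds, let $u>0$ be arbitrary. We may assume $0<\Omega(u)<\infty$, since $\Omega(u)=0$ forces $Q=0$ on $\Sigma$. By (8), every pair satisfies

$$Q[V_1]-Q[V_0]\le\Omega(u)\big(1+d_1(V_0,V_1)^2/u^2\big).$$

Set $\lambda=u^2/(24\,\Omega(u))$. By (10) and Lemma 2, one $H$ with $\|H\|_{\rm op}\le1/4$ satisfies, for all pairs,

$$\Psi(H;V_0,V_1)-\lambda(Q[V_1]-Q[V_0])\ge-u^2/24.$$

Applying this to pairs of rank one gives a number $t$ such that

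$$|m_H(f)-\lambda Q[f]-t|+v_H(f)\le u^2/48\qquad\text{for all }f\in\Sigma. \tag{16}$$

Let $\widehat Q=(U_H-t)/\lambda$. By (9),

$$\mathbf P_f\big(|\widehat Q-Q[f]|>\Omega(u)\big)\le2e^{-u^2/48}.$$

Taking $u=10\sqrt{\log(1/\gamma)}$ and using (8) bounds $e_\gamma$. For $u=1$, (16) bounds the mean squared error by $\lambda^{-2}(48^{-2}+48^{-1})\le16\,\Omega(1)^2$.

Finally, for $u=1$, (16) at $f=0$ gives $|t|\le1/48$. The operator $H/\lambda$ then shows that (5) is at most $C\Omega(1)$. Conversely, the root mean squared error of any $U_H$ is at most twice the expression in braces in (5). ∎

### B.2. Proofs of Corollaries 1 and 2

For Corollary 1, the inequality $\omega\le\Omega$ is immediate. Take a pair admissible for $\Omega(u)$ and $0<s<\min(m_\pm)/(T^2\max(m_\pm))$. By (4), $|Q[V_0]|\le T^2\max(m_\pm)$, so some $f\in\Sigma$ has $Q[f]=-sQ[V_0]$. By convexity of $d_1^2$, the pair $V_i'=(sV_i+f\otimes f)/2$ is admissible for $\omega(u)$. It has $Q[V_1']=s(Q[V_1]-Q[V_0])/2$.

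Corollary 2(a) follows from Theorem 3 at levels $\gamma/N$ and $\gamma$, a union bound, and (8).

For (b), let $V$ be admissible for $\omega^0(\Sigma_0)$, scaled down if necessary so that $|Q[V]|\le m$. Choose $f\in\Sigma_j$ with $Q[f]=-Q[V]$. By (7), the pair $V_0=(V+f\otimes f)/2$, $V_1=f\otimes f/2$ is admissible for $\omega_j(1)$. ∎

### B.3. Proof of Theorem 6

Put $w=\omega^0(\Sigma)$. The pairs $(0,V)$ and (7) give $\omega(1)\ge w$, so $r_{1/4}^2\ge cT^{-2}w$. Thresholding an estimator of $\sqrt Q$ gives $r_{1/4}^2\le32\,\mathcal R(\sqrt Q)^2$. It remains to show that $\mathcal R(\sqrt Q)^2\le Cw$ when $w<\infty$.

Write $Q[f]=\|Jf\|^2$, with $J$ a linear map into a Hilbert space. We claim that some operator $L$ satisfies

$$\|L^*L\|_2\le w,\qquad\sup_{f\in\Sigma}\|Jf-LAf\|^2\le w. \tag{17}$$

Balls of the Schatten 4-class are weakly compact, so it suffices to treat finitely many $f_1,\dots,f_m\in\Sigma$. Let $\bar A$ and $\bar J$ have columns $Af_j$ and $Jf_j$. By definition of $w$,

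$$\max\Big\{\langle\bar J^*\bar J,P\rangle:\ 0\preceq P\preceq{\rm diag}(p),\ \textstyle\sum_jp_j\le1,\ \|\bar AP\bar A^*\|_2\le1\Big\}\le w.$$

This program is strictly feasible. Conic duality gives $\Gamma\succeq0$ and a self-adjoint $H$ with

$$\bar J^*\bar J\preceq\bar A^*H\bar A+\Gamma,\qquad\|H\|_2+\max_j\Gamma_{jj}\le w.$$

We may replace $H$ by its positive part. As in Douglas (1966), the map $(H^{1/2}\bar Ay,\Gamma^{1/2}y)\mapsto\bar Jy$ is well defined and extends to a contraction. Thus $\bar J=K_1H^{1/2}\bar A+K_2\Gamma^{1/2}$ with contractions $K_1,K_2$. The operator $L=K_1H^{1/2}$ proves the claim.

The statistic $U=U_{L^*L}$ has mean $s^2=\|LAf\|^2$ and variance $v\le4ws^2+2w^2$. Therefore

$$\mathbf E\big(\sqrt{U_+}-s\big)^2\le\min\big(\sqrt v,\ v/s^2\big)\le6w.$$

By (17), $|s-\sqrt{Q[f]}|\le\sqrt w$, which completes the proof. ∎

## Appendix C. Proof of Theorem 7

*Upper bounds.* Identify $H$ with its kernel and replace $U_H$ by

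$$\frac1{n-1}\sum_{j\ne k}x_jx_kH(t_j,t_k),$$

with $x_j=1$ in [M3]. Its mean is $n\langle HAf,Af\rangle$, as in model (1). Hoeffding's variance formula bounds its variance by $C_B(4n\|HAf\|^2+2\|H\|_2^2)$, where $C_B$ depends only on $B$. This is $C_B$ times the variance $v_H$ in model (1).

Inequalities (11), (16) and (17) are deterministic and remain available. The last two give the mean squared errors. With (11), Chebyshev's inequality bounds each testing error by

$$\frac{C_Bv_H}{(v_H+\Delta^2/48)^2}\le\frac{12C_B}{\Delta^2}.$$

We conclude as in Section A.4, using (8).

*Lower bounds.* Take the priors of Proposition 1 with $u=1$, and keep the notation $b_i,D_i,D$ of Section A.3. It suffices to show that, for some $a=a(T,B)\le1/(40T)$, every test between the priors $af_0$ and $af_1$ has cumulative error above $1/2$. The lower bounds then follow as before.

*Models [M1] and [M2].* Let $k_i(s,t)$ be the covariance function of $Ah_i$, and let $\mathsf K_i=(k_i(t_j,t_l))_{j,l}$. By (4), $k_i(t,t)\le T^2B^2$.

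Under hypothesis $i$, use Gaussian noise with conditional covariance $\mathsf N_i=I$ in [M1], and $\mathsf N_i=I-a^2{\rm diag}(\mathsf K_i)$ in [M2]. For small $a$, $\mathsf N_i\succeq I/2$. Put

$$\mathsf D=(\mathsf N_1+a^2\mathsf K_1)-(\mathsf N_0+a^2\mathsf K_0).$$

Conditionally on the design, repeat the construction of Section A.3. Under $\widetilde{\mathbf P}$, the responses have means $a(Ah_i+b_i)(t_j)$, and their covariance is $\mathsf N_i$ plus the positive part ($i=0$) or negative part ($i=1$) of $\mathsf D$. The data are then independent of $i$ under $\widetilde{\mathbf P}$, and

$$K\le na^2\,\mathbf E\|A(h_i-f_i)+b_i\|^2+\mathbf E\|\mathsf D\|_2^2.$$

The first term is at most $Ca^2$. The off-diagonal entries of $\mathsf D$ contribute at most $a^4n^2\|D\|_2^2\le4a^4$. In [M2] the diagonal of $\mathsf D$ vanishes.

In [M1], let $\psi(t)$ be the vector of values at $t$ of the columns of $AR_i$. Let $\Gamma$ be the Gram matrix of the columns of $R_i$ for $\|\cdot\|_{\Sigma_i}$, so that ${\rm Tr}\,\Gamma\le1$. Then

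$$k_i(t,t)=|\psi(t)|^2=\big(AR_i\psi(t)\big)(t)\le B\big(\psi(t)^\top\Gamma\psi(t)\big)^{1/2}.$$

By Proposition 1(iii), $\int\psi\psi^\top d\nu\preceq I/n$. Hence $n\int k_i(t,t)^2d\nu\le B^2$, and the diagonal contributes at most $2a^4B^2$.

In both models $K\to0$ as $a\to0$, uniformly over the pairs. The claim follows from (13).

*Model [M3].* The functions $p_i=1+aAf_i$ are densities bounded below by $1/2$. Let $\zeta_i\sim\mathcal N(0,D_i)$ be independent of $g$, and put

$$\beta_i=A(h_i-f_i)+b_i,\qquad\psi_i=\beta_i+\zeta_i.$$

By (12), the law of $p_i+a\psi_i$ does not depend on $i$. Neither does the function $\mathbf E(p_i+a\psi_i)^{\otimes n}$, which need not be positive.

Drop the index $i$. Let $\psi'=\beta+\zeta'$, with $\zeta'$ an independent copy of $\zeta$, and set $\Theta=n\int\psi\psi'p^{-1}d\nu$. Since $\psi$ and $\psi'$ integrate to zero, the Cauchy–Schwarz inequality gives

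$$\big\|\mathbf E[(p+a\psi)^{\otimes n}\,|\,g]-p^{\otimes n}\big\|_{L_1}^2\le\mathbf E\big[(1+a^2\Theta/n)^n\,|\,g\big]-1\le\mathbf E\big[e^{a^2|\Theta|}\,|\,g\big]-1.$$

Given $g$, the variable $\Theta$ is a sum of three terms:

* a constant bounded by $2n\|\beta\|^2$;
* a centered Gaussian variable of variance at most $16n\|\beta\|^2$;
* a Gaussian chaos of order two of variance at most $16$.

Proposition 1(ii) and hypercontractivity give $(\mathbf E|\Theta|^k)^{1/k}\le Ck$. So $\mathbf Ee^{a^2|\Theta|}-1\le Ca^2$ for small $a$. Both mixtures $\mathbf Ep_i^{\otimes n}$ are therefore within $Ca$ in $L_1$ of the same function, and the claim follows. ∎

## Appendix D. Proofs of the results of Section 5

### D.1. Proof of Proposition 2

Here $Q[f]=\sum\theta_{kl}\theta_{lk}$. Let $c_{kl}=k^{2\sigma_1}+l^{2\sigma_2}$, $\ \mathcal M=\{(k,l):c_{kl}c_{lk}\le M^2\}$ and $N=|\mathcal M|$. For $k\ge l$,

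$$\sqrt{c_{kl}c_{lk}}\asymp\max\{k^{\sigma_1+\sigma_2},(kl)^{\sigma_2}\}.$$

Since $1/2<\sigma_2/(\sigma_1+\sigma_2)<1$, summing over $k$ gives $N\asymp M^{1/\sigma_2}\log M$. Only $o(N)$ of these pairs have $k=l$. Choose $M$ so that $M\sqrt N\asymp\varepsilon^{-2}$. The claimed rate is then $\varepsilon+1/M$.

The unbiased quadratic estimator of $\sum_{\mathcal M}\theta_{kl}\theta_{lk}$ has bias at most $1/M$ for $Q[f]$, and variance at most $2N\varepsilon^4+4\varepsilon^2$. This gives the upper bound for $\mathcal R(Q)$, and hence for $r_\gamma^2$.

For the lower bound, let $V_0$ be diagonal, with variances $1/(Nc_{kl})$ for $(k,l)\in\mathcal M$, $k\ne l$. Obtain $V_1$ by giving each pair $(\theta_{kl},\theta_{lk})$ the covariance $1/(NM)$. The definition of $\mathcal M$ ensures that $V_1\succeq0$. We have

$$Q[V_0]=0,\qquad Q[V_1]\asymp1/M,\qquad\|V_1-V_0\|_2\le1/(M\sqrt N).$$

Theorem 3, (7) and (8) give $r_\gamma^2\gtrsim1/M$. Finally, fix $\theta_{12}$ at a small constant and compare $\theta_{21}=0$ with $\theta_{21}=\varepsilon$, all other coefficients being zero. This gives $r_\gamma^2\gtrsim\varepsilon$. ∎

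### D.2. Proof of Proposition 3

Take a pair admissible for $w_\varepsilon(z)$, and consider the diagonal of $V_1-V_0$. Let $v$ be its negative part on the first signal and $v'$ its positive part on the second. Then

$$\langle c,v\rangle\le1,\qquad\langle c,v'\rangle\le1,\qquad\|v\|_2^2+\|v'\|_2^2\le z^2\varepsilon^4.$$

So $(v+v')/2$ is admissible for $w^+(z/\sqrt2)$, and $Q[V_1]\le\langle q,v+v'\rangle\le2w^+(z/\sqrt2)$.

Conversely, take a finitely supported $v$ that nearly attains $w^+(z/\sqrt2)$. Put ${\rm diag}(v)$ on the first signal for $V_0$ and on the second for $V_1$. Add to both a tensor $f\otimes f$ with $Q[f]=\langle q,v\rangle$ and $\|f\|_\Sigma=o(1)$, and rescale by $1-o(1)$. This shows that $w_\varepsilon(z)\sim2w^+(z/\sqrt2)$.

We have $q_l\le c_l^\beta$. For $h=f_1-f_0$ as in the definition of $\ell_\varepsilon$, the Cauchy–Schwarz and Hölder inequalities give

$$|Q[f_1]|\le2\Big(\sum_{s,l}c_l^{2\beta-1}h_{sl}^2\Big)^{1/2}\lesssim\varepsilon+\varepsilon^{2(1-\beta)}=o(\varepsilon^\kappa).$$

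Theorem 4 therefore applies.

For the last assertion, $\omega^0(\Sigma)\ge w^+(1)$, so Corollary 2 gives the lower bound. The upper bound holds already on $\Sigma$, by combining the two one-sided tests. ∎

### D.3. Proof of Proposition 4

Let $\varepsilon=1$, $\mathbb H=\mathbb R^m$, $r=m^{3/8}$ and $N=\lceil e^{2r^2}\rceil$. Let $\Sigma$ be the $\ell_1$ ball of $\mathbb R^{2N}$, and take

$$Q[f]=\sum_{j\le N}f_j^2+4\sum_{j>N}f_j^2.$$

Draw the columns $a_j$ of $A$ independently and uniformly on the sphere of radius $r$.

Spherical concentration and a union bound give $\max_{j\ne k}|\langle a_j,a_k\rangle|\le5m^{-1/8}r^2$ with probability tending to one. On this event,

$$\|Af\|^2\ge r^2\big(Q[f]/4-5m^{-1/8}\big)\qquad\text{for all }f\in\Sigma.$$

So $Q[f]\ge24m^{-1/8}$ implies $\|Af\|^2\ge m^{5/8}\gg\sqrt m$. The null hypothesis is $\{0\}$, and the chi-square test gives $r_{1/4}\to0$.

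Now take the uniform priors on the first $N$ and on the last $N$ basis vectors. Under them $\sqrt Q$ equals $1$ and $2$ respectively. The two mixture densities with respect to $\mathcal N(0,I)$ are averages of $N$ independent random functions, all with the same law and with squared $L_2$ norm $e^{r^2}$. Their expected squared $L_2$ distance is at most $2e^{r^2}/N\to0$.

Some realization of $A$ thus satisfies the inner product bound and makes the two mixtures asymptotically indistinguishable. For this realization, $\mathcal R(\sqrt Q)^2\ge1/4-o(1)$. ∎

## References

* Baraud, Y. (2002). Non-asymptotic minimax rates of testing in signal detection. *Bernoulli* 8.
* Barvinok, A. (1995). Problems of distance geometry and convex properties of quadratic maps. *Discrete Comput. Geom.* 13.
* Bickel, P. and Ritov, Y. (1988). Estimating integrated squared density derivatives: sharp best order of convergence estimates. *Sankhyā A* 50.
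* Cai, T. and Low, M. (2004). An adaptation theory for nonparametric confidence intervals. *Ann. Statist.* 32.
* Cai, T. and Low, M. (2005). Nonquadratic estimators of a quadratic functional. *Ann. Statist.* 33.
* Comminges, L. and Dalalyan, A. (2013). Minimax testing of a composite null hypothesis defined via a quadratic functional in the model of regression. *Electron. J. Stat.* 7. arXiv:1208.1823.
* Dines, L. (1941). On the mapping of quadratic forms. *Bull. Amer. Math. Soc.* 47.
* Donoho, D. (1994). Statistical estimation and optimal recovery. *Ann. Statist.* 22.
* Donoho, D., Liu, R. and MacGibbon, B. (1990). Minimax risk over hyperrectangles, and implications. *Ann. Statist.* 18.
* Donoho, D. and Nussbaum, M. (1990). Minimax quadratic estimation of a quadratic functional. *J. Complexity* 6.
* Douglas, R. (1966). On majorization, factorization, and range inclusion of operators on Hilbert space. *Proc. Amer. Math. Soc.* 17.
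* Ermakov, M. (1990). Minimax detection of a signal in a Gaussian white noise. *Theory Probab. Appl.* 35.
* Fan, J. (1991). On the estimation of quadratic functionals. *Ann. Statist.* 19.
* Fan, K. (1953). Minimax theorems. *Proc. Nat. Acad. Sci. USA* 39.
* Ibragimov, I., Nemirovskii, A. and Khas'minskii, R. (1986). Some problems on nonparametric estimation in Gaussian white noise. *Theory Probab. Appl.* 31.
* Ingster, Yu., Sapatinas, T. and Suslina, I. (2012). Minimax signal detection in ill-posed inverse problems. *Ann. Statist.* 40.
* Ingster, Yu. and Suslina, I. (2003). *Nonparametric Goodness-of-Fit Testing under Gaussian Models.* Springer.
* Juditsky, A. and Nemirovski, A. (2016). Hypothesis testing via affine detectors. *Electron. J. Stat.* 10. arXiv:1604.02576.
* Juditsky, A. and Nemirovski, A. (2018). Near-optimality of linear recovery in Gaussian observation scheme under $\|\cdot\|_2^2$-loss. *Ann. Statist.* 46. arXiv:1602.01355.
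* Juditsky, A. and Nemirovski, A. (2020). Estimating linear and quadratic forms via indirect observations. *Bernoulli* 26. arXiv:1612.01508.
* Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113.
* Lieb, E. (1973). Convex trace functions and the Wigner–Yanase–Dyson conjecture. *Adv. Math.* 11.
* Neykov, M. (2025). Polynomial-time near-optimal estimation over certain type-2 convex bodies. arXiv:2512.22714.
* Pinsker, M. (1980). Optimal filtration of square-integrable signals in Gaussian noise. *Probl. Inf. Transm.* 16.
* Robins, J., Tchetgen Tchetgen, E., Li, L. and van der Vaart, A. (2009). Semiparametric minimax rates. *Electron. J. Stat.* 3.
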